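\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\bC}{\mathsf{C}}
\newcommand{\bM}{\mathsf{M}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bR}{\mathsf{R}}
\newcommand{\bQ}{\mathsf{Q}}
\newcommand{\tK}{\widetilde{\mathsf{K}}}
\newcommand{\CAP}{\mathsf{Cap}}
\newcommand{\TUBE}{\mathsf{Tube}}
\newcommand{\LH}{\mathit{LH}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\eps}{\epsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}

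\begin{document}
\title{Gromov-Witten/Pairs descendent correspondence for logarithmic 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Gromov-Witten/Pairs descendent correspondence for nonsingular
projective toric 3-folds relative to an arbitrary torus invariant divisor.
The result is fully equivariant and allows all insertions from logarithmic
cohomology. We then prove the non-equivariant correspondence for every
rational 3-fold relative to a simple normal crossings divisor with
birationally ruled components. An example is $\PP^3$ relative to any number
of general planes. For arbitrary 3-folds, we reduce the correspondence for
normal crossings boundary to the case of nonsingular boundary.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Log 3-folds}
A {\em log variety} $Y$ is a nonsingular complex projective variety together
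with a simple normal crossings divisor
$$\partial Y=D_1+\cdots+D_k\ ,$$
which may be empty. The {\em interior} is $Y^\circ=Y\setminus\partial Y$.
Boundary components and products are again log varieties. A {\em model} of
$Y$ is a nonsingular projective modification $Y^\dagger\to Y$ given by a
subdivision of the cone complex $\Sigma_Y$. After passing to a model, we may
assume that all intersections of the $D_i$ are connected. Then $\Sigma_Y$ is
a union of coordinate faces of $\R_{\geq0}^k$.

Let $T$ be a torus, possibly trivial, which acts on $Y$ and preserves the
boundary. The {\em logarithmic cohomology} of $Y$ is the limit over models,
$$\LH^*_T(Y)=\varinjlim H^*_T(Y^\dagger,\C)\ .$$

Let $Y$ be a log 3-fold. A {\em degree} $s=(\beta;\eps_1,\ldots,\eps_n)$
consists of a class $\beta\in H_2(Y,\Z)$ and nonzero integral points
$\eps_j\in\Sigma_Y$, the {\em ends}, with
$$\eps_1+\cdots+\eps_n=(\beta\cdot D_1,\ldots,\beta\cdot D_k)\ .$$
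On a suitable model, $\eps_j$ is $m_j$ times the generator of the ray of a
boundary component $D(\eps_j)$. The class $\beta$ has a unique compatible
lift to the model, and the $j^{th}$ end prescribes a tangency of order $m_j$
to $D(\eps_j)$. We set
$$|s|=\sum_j m_j\ ,\qquad c_s=\int_\beta c_1(T_Y^{\log})\ .$$
The {\em evaluation space} for curves of degree $s$ with $\ell$ markings is
the log variety
$$W=Y^\ell\times\prod_{j=1}^n D(\eps_j)\ .$$

\subsection{Descendents}
Let $\alpha=(\alpha_1,\ldots,\alpha_\ell)$ be a vector of positive integers.
Let $\overline M'_{g,\ell}(Y,s)$ be the moduli space of logarithmic stable
maps of degree $s$ whose domains may be disconnected, but have no collapsed
connected components. The Gromov-Witten descendent class is
$$\bZ'_{\mathsf{GW}}(Y,s\,|\,\alpha)=\sum_g u^{2g-2}\
\ev_*\Big(\prod_{i=1}^\ell\psi_i^{\alpha_i-1}\cap
[\overline M'_{g,\ell}(Y,s)]^{vir}\Big)\ .$$

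Maulik and Ranganathan \cite{MR1} have constructed moduli spaces
$P_\chi(Y,\beta)$ of stable pairs on expansions of $Y$. Let $\mathbb F$ be
the universal sheaf on the universal expansion. On the $\ell^{th}$ fiber
power of the universal expansion, cap the virtual class with
$\prod_i\mathrm{ch}_{1+\alpha_i}(\mathbb F_i)$. Push the result forward to
the product of $Y^\ell$ with the logarithmic Hilbert schemes of points of the
boundary components, and transfer it to $W$ by the logarithmic Nakajima
correspondences of \cite{MR2}. The sum over $\chi$ with weights $q^\chi$ is
the stable pairs descendent class $\bZ_{\mathsf P}(Y,s\,|\,\alpha)$. The ends
are labelled in both theories, so we do not divide by their permutations.

Both classes are independent of the model of $Y$ and are defined on every
model of $W$, see \cite{AW,MR2,MR4}. The tropical curves of a given degree
have finitely many combinatorial types, so all coefficients of both series
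are pulled back from a single model of $W$. We view the coefficients in
$\LH^*_T(W)$.

\subsection{Correspondence}
Pandharipande and Pixton \cite{PP} have constructed a universal matrix
$$\tK_{\alpha,\widehat\alpha}\in\mathbb Q[i,c_1,c_2,c_3]((u))$$
indexed by partitions of positive size. We evaluate $c_1,c_2,c_3$ on
$T^{\log}_Y$. Let $P$ be a set partition of $\{1,\ldots,\ell\}$, and let a
partition $\widehat\alpha_J$ be given for each $J\in P$. Products of small
diagonals give maps
$$\Delta_P:Y^P\to Y^\ell\ ,\qquad
\Delta_{\widehat\alpha}:Y^P\to\prod_{J\in P}Y^{\ell(\widehat\alpha_J)}\ .$$
In logarithmic cohomology, the push-forward by $\Delta_P$ is taken along the
strict transform. Define
\begin{equation}\label{rule}
\overline{\bZ}_{\mathsf{GW}}(Y,s\,|\,\alpha)=
\sum_P\sum_{(\widehat\alpha_J)}\Delta_{P*}\Big(\prod_{J\in P}
\tK_{\alpha_J,\widehat\alpha_J}\cdot\Delta_{\widehat\alpha}^*\,
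\bZ'_{\mathsf{GW}}(Y,s\,|\cup_J\widehat\alpha_J)\Big)\ ,
\end{equation}
where $\tK_{\alpha_J,\widehat\alpha_J}$ is pulled back from the factor of
$Y^P$ indexed by $J$.

\begin{Conjecture}\label{conj}
The series $\bZ_{\mathsf P}(Y,s\,|\,\alpha)$ is rational in $q$, and
$$(-q)^{-(c_s+|s|)/2}\ \bZ_{\mathsf P}(Y,s\,|\,\alpha)=
(-iu)^{c_s+n}\ \overline{\bZ}_{\mathsf{GW}}(Y,s\,|\,\alpha)$$
after the substitution $-q=e^{iu}$.
\end{Conjecture}

Conjecture \ref{conj} is the logarithmic descendent conjecture of \cite{MR2},
written as an identity of classes. Numerical invariants are obtained by
integration against elements of $\LH_T^*(W)$. For empty boundary, the
statement is Conjecture 2 of \cite{PP}. For nonsingular boundary, it goes
back to \cite{PPq}, see also \cite{Ob}.

A log 3-fold is {\em toric} if the underlying variety is toric and the
boundary is any union of toric divisors.

\begin{Theorem}\label{toric}
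Conjecture \ref{conj} holds for every toric log 3-fold, equivariantly for the
3-dimensional torus, in all degrees and for all descendents.
\end{Theorem}

Two cases of Theorem \ref{toric} were known, and our proof uses both:
\begin{enumerate}
\item[(i)] empty boundary and arbitrary descendents
\cite[Theorems 1 and 7]{PP},
\item[(ii)] arbitrary toric boundary, primary insertions, and boundary
conditions in logarithmic cohomology \cite[Theorem A]{MR4}.
\end{enumerate}
The extension of (ii) to descendents is proposed in \cite{MR4}. Descendent
correspondences relative to nonsingular divisors were proven for several
projective bundles in \cite{PPq}.

\subsection{Beyond toric geometry}\label{beyond}
From Theorem \ref{toric}, we derive the correspondence for a large class of
geometries without torus actions.

\begin{Theorem}\label{ruled}
Let $Y$ be a log 3-fold whose boundary components are birationally ruled
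surfaces. If the underlying 3-fold is rational, then the non-equivariant
Conjecture \ref{conj} holds for $Y$.

More generally, it suffices that the underlying 3-fold be birational to a
nonsingular projective 3-fold which satisfies the non-equivariant Conjecture
\ref{conj} with empty boundary.
\end{Theorem}

No positivity is assumed, the double curves of $\partial Y$ may have any
genus, and insertions of odd degree are allowed.

\begin{Corollary}\label{cor}
The non-equivariant Conjecture \ref{conj} holds for
\begin{enumerate}
\item[(i)] $\PP^3$ relative to any simple normal crossings union of planes,
quadrics, and cubics,
\item[(ii)] any nonsingular projective rational 3-fold relative to a
reducible anti-canonical divisor with simple normal crossings.
\end{enumerate}
\end{Corollary}

The case of five planes in $\PP^3$, the first arrangement of log general
type, is singled out in \cite{MR4} as open even for primary insertions.

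Theorem \ref{ruled} follows from a reduction which applies to all log
3-folds. Let $S$ be a log variety with a line bundle $N$. The bundle
$$\pi:\PP(N\oplus\cO)\to S$$
has a section $S_0$ with normal bundle $N$ and a disjoint section $S_\infty$.
We denote the total space by
$$\bQ(N)\ ,\qquad\CAP(N)\ ,\qquad\TUBE(N)$$
when the boundary is $\pi^{-1}(\partial S)$,
$\pi^{-1}(\partial S)+S_\infty$, and $\pi^{-1}(\partial S)+S_0+S_\infty$
respectively. The group $G=\C^*$ scales $N$ with equivariant parameter $t$.

Call a nonsingular projective surface {\em admissible} if, over the surface
and over all its iterated blow-ups at points, all taken with empty boundary,
the bundles $\bQ(N)$, $\CAP(N)$, and $\TUBE(N)$ satisfy Conjecture \ref{conj}
$G$-equivariantly for every $N$. The condition involves only nonsingular
boundary divisors.

\begin{Theorem}\label{reduction}
Let $Y$ be a log 3-fold with admissible boundary components. If the
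non-equivariant Conjecture \ref{conj} holds for the underlying 3-fold with
empty boundary, then it holds for $Y$.
\end{Theorem}

In particular, the $\C^*$-equivariant conjecture for nonsingular boundary
implies the non-equivariant conjecture for all normal crossings boundaries.
We do not prove Conjecture \ref{conj} in full: Theorem \ref{reduction} leaves
the cases of empty and nonsingular boundary as hypotheses. For empty
boundary, further results are due to Pandharipande and Pixton \cite{PPq} for
complete intersections, to Pardon \cite{Pardon} for primary insertions and
nef anti-canonical class, and to Anderson and Joyce \cite{AJ} for rationality
in positive classes.

\subsection{Plan of the paper}
Section \ref{degen} recalls the degeneration formula of \cite{MR2} and proves
four lemmas used throughout. In Section \ref{removal}, we compare a log
3-fold with the result of deleting some of its boundary components. The
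exchange of tangencies for descendents used there is due to Maulik and
Pandharipande \cite{MP} for divisors and to Hu, Li, and Ruan \cite{HLR} for
blow-ups. In Gromov-Witten theory alone, logarithmic invariants are
reconstructed from absolute invariants in \cite{MR3}, by an induction which
involves the genus. As in \cite{MR4}, our inductions use only data visible in
both theories.

Theorem \ref{toric} is proven in Section \ref{tor} by moving one marking at a
time to a fixed point of the interior. Caps and tubes over log surfaces are
treated in Section \ref{bundles}. The main step there is a divisibility
argument on the evaluation space of a very negative cap. Theorems
\ref{ruled} and \ref{reduction} are proven in Section \ref{final}.

\section{Degeneration}\label{degen}

\subsection{Defects}
Let $\bA=\C((\sqrt{-q}))\times\C((u))$. We embed the field
$\bR=\C(\sqrt{-q})$ in $\bA$ by expansion at $q=0$ and by the substitution
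$\sqrt{-q}=e^{iu/2}$. The two sides of Conjecture \ref{conj} together form a
class
$$\bZ(Y,s)\in\LH^*_T(W)\otimes\bA\ .$$
We suppress $\alpha$. A statement about $\ell$ markings refers to all
$\alpha$ of length $\ell$. By the homogeneity of $\tK$
\cite[Section 7.3]{PP}, the class has complex dimension
\begin{equation}\label{dim}
c_s+n+\ell-\sum_i(\alpha_i-1)\ .
\end{equation}

A class is {\em matched} if its coefficients lie in $\bR$. A degree, or a log
3-fold, is matched if all of its classes are. Conjecture \ref{conj} says that
$Y$ is matched. The {\em defect} $\delta\bZ$ is the image of $\bZ$ in
$\LH_T^*(W)\otimes(\bA/\bR)$. Defects commute with pull-back and
push-forward, and $\delta(\bZ_1\bZ_2)=\bZ_1\,\delta\bZ_2$ if $\bZ_1$ is
matched.

The equivariant cohomology of a nonsingular projective variety is free over
$H^*_T=H^*_T(\mathrm{pt})$ and satisfies Poincar\'e duality. So the vanishing
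of a defect can be tested by integration against classes, after inverting
equivariant parameters, on the fixed locus of any subtorus, or after
pull-back along a surjection of nonsingular projective varieties.

\subsection{The degeneration formula}\label{formula}
Let $\cY$ be a projective log smooth degeneration of a log 3-fold over a
nonsingular curve. Let $\cP$ be the polyhedral complex of the special fiber,
the slice of $\Sigma_\cY$ at height 1. After base change and subdivision,
every rational point $v\in\cP$ gives a component $Y_v$ of the special fiber,
which is a log 3-fold. The evaluation spaces form a degeneration $\cW$ with
components $W_w$. Here $w$ records a point of $\cP$ for each marking and an
asymptotic position for each end.

A {\em tropical curve} $\gamma$ is a rational polyhedral complex in $\cP$ of
dimension at most 1, possibly disconnected. The edges have positive integer
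weights, and each vertex $v$ has a nonzero effective class $\beta_v$ on
$Y_v$. The markings are placed at vertices and the ends on unbounded edges,
so $\gamma$ has a position $w$. A choice of a partition $\mu_e$ of the weight
of each bounded edge $e$ gives a degree $s_v$ on each $Y_v$.

The classes $\bZ$ of the fibers are restrictions of a class $\bZ(\cY,s)$ on a
model of $\cW$. We will use the following result of Maulik and Ranganathan
\cite[Theorems B and C, and Part 2]{MR2}.

\vspace{8pt}
\noindent{\bf Degeneration formula.} {\em For every rational position $w$,
\begin{equation}\label{glue}
\bZ(\cY,s)\big|_{W_w}=\sum_{\gamma}\sum_{(\mu_e)}\
\prod_e\frac{(-1)^{\ell(\mu_e)}\prod_i\mu_{e,i}}{|\Aut(\mu_e)|}\
\mathrm{pr}_*\,\Delta^*\prod_v\bZ(Y_v,s_v)\ .
\end{equation}
The first sum is over the finitely many tropical curves of total degree $s$
and position $w$ which are rigid when $w$ is fixed. The logarithmic diagonal
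$\Delta$ identifies the ends on the two sides of each bounded edge, and
$\mathrm{pr}$ forgets these ends.}
\vspace{8pt}

A vertex which can slide along its edges does not occur in a rigid curve. A
component which is a line without vertices contributes a diagonal class.

Formula \eqref{glue} is the formula of \cite{MR2} before integration, written
in the form used by Parker \cite{Parker}. The translation is as follows. The
decomposition of the virtual class holds for every sufficiently fine
polyhedral structure on the space of tropical curves. Choose one, and a model
of $\cW$ with $w$ as a vertex, for which evaluation maps cells onto cells.
Make all vertices integral by base change. The Cartier divisor $W_w$ then
pulls back to the sum of the divisors indexed by the vertices $\gamma$ over
$w$. For stable pairs, we apply this to the fiber power of the universal
expansion, which is flat over the moduli space. The splitting theorem of
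\cite{MR2} expresses the virtual class of each such divisor through the
vertices. The sum over partitions comes from the Nakajima decomposition of
the diagonal of the logarithmic Hilbert scheme. Cotangent lines, universal
sheaves, log tangent bundles, and logarithmic diagonals all restrict to the
corresponding objects for $Y_v$, so the rule \eqref{rule} is respected. Since
the constructions are canonical, \eqref{glue} is equivariant for any torus
acting on the family. The torus may act on the base.

If the torus fixes the base and $\xi$ is a class on a model of $\cW$ with
reduced special fiber, then
\begin{equation}\label{num}
\int_W\bZ\cdot\xi=\sum_w\int_{W_w}\bZ(\cY,s)\cdot\xi\ ,
\end{equation}
where $W$ is the general fiber and $w$ runs over the vertices of the model.
In all our families, $s$ is determined by its image in the total space, so no
sum over degrees is needed on the left. If $\cY$ is a family over
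$\mathbb A^1$ which is trivial away from $0$, every class on the general
fiber extends: use the closure of the graph of the trivialization as a
correspondence. The general fiber of such a family is therefore matched if
all the $Y_v$ are.

\subsection{Normal cones of the boundary}\label{cube}
Let $I$ be a set of boundary components of $Y$, and let $Y_-$ be obtained by
deleting them from the boundary. The {\em $I$-degeneration} of $Y_-$ is the
fiber product over $Y\times\mathbb A^1$ of the blow-ups along $D_i\times0$
for $i\in I$. Its complex is
$$\cP=\{\,x\in\Sigma_Y\ |\ x_i\leq1\ \text{ for } i\in I\,\}\ .$$
The component at the origin is $Y$. For $v\neq0$, the component $Y_v$ is a
fiber product of $\PP^1$-bundles over a stratum, one for each nonzero
coordinate of $v$. The factor is a cap if $i\in I$ and $x_i=1$, and a tube
otherwise.

Let $\cD_i$ be the strict transform of $D_i\times\mathbb A^1$ for $i\in I$,
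and let $\cD_i=0$ for $i\notin I$. For a vertex $v$ of a tropical curve, let
$\overline\beta_v$ be the image of $\beta_v$ in $Y$, and let $\eps_e$ be the
weighted outgoing edge vectors. By pulling back $D_i$, we obtain the
balancing condition
\begin{equation}\label{bal}
\sum_{e\ni v}(\eps_e)_i+\beta_v\cdot\cD_i=\overline\beta_v\cdot D_i\ .
\end{equation}
If $\overline\beta_v=0$, then $\beta_v$ lies in the fibers of $Y_v$ and
$\beta_v\cdot\cD_i\geq0$. Such a vertex becomes balanced after we attach a
half-line of weight $\beta_v\cdot\cD_i$ in each coordinate direction.

For $I=\emptyset$, we obtain the {\em trivial family} $Y\times\mathbb A^1$
with $\cP=\Sigma_Y$. The boundary divisors $E_w$ of the models of $W$
correspond to the rays through rational points $w\neq0$ of $\Sigma_W$, and
$W_w$ surjects onto $E_w$. So \eqref{glue} decides whether $\delta\bZ$
restricts to zero on $E_w$.

\begin{Lemma}\label{deligne}
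Let $\delta$ be an equivariant class on a nonsingular projective variety
which restricts to zero on nonsingular invariant divisors $E_1,\ldots,E_r$.
Then $\delta\cdot\xi$ depends only on the restriction of $\xi$ to the
complement of $\bigcup E_i$.
\end{Lemma}

\begin{proof}
A class vanishing on the complement is a sum of push-forwards from the $E_i$
\cite[Corollaire 8.2.8]{D3}. The equivariant case follows from projective
approximations to the Borel construction.
\end{proof}

All nonsingular projective compactifications of an open variety have the same
image in its cohomology. So the test classes $\xi$ in Lemma \ref{deligne} may
be taken from any such compactification of the complement.

\subsection{Tubes}
Let $N$ be a $T$-equivariant line bundle on a log surface $S$. The complex of
$\TUBE(N)$ is $\Sigma_S\times\R$, with coordinates $(x,h)$ and with
$S_\infty$ in the direction $h>0$. The complex of $\CAP(N)$ is the part where
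$h\geq0$. An end is {\em vertical} if $x=0$. The following is a form of the
standard rigidification of rubber invariants.

\begin{Lemma}\label{rubber}
Suppose a degree on $\TUBE(N)$ has a marking or a non-vertical end. There is
a surjection $\kappa:W^\dagger\to E$ from a model of $W$ to a nonsingular
projective variety, generically the quotient by $G$, for which the
$T\times G$-equivariant class $\bZ$ is pulled back from
$H^*_T(E)\otimes\bA$. In particular, $\bZ$ is matched for $T\times G$ if it
is matched for $T$.
\end{Lemma}

\begin{proof}
In the trivial family, let $w\neq0$ be the position at which all markings and
ends issue from $(0,1)$. Translation by the base coordinate, viewed as an
element of $G$, is a log birational automorphism of the family. It identifies
$W_w$ with $W$, and the restriction of the class to $W_w$ with $\bZ$. Let
$\kappa$ be the map $W_w\to E=E_w$. Then $\bZ=\kappa^*(\bZ|_E)$.

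Let $\C^*$ scale the base. A diagonal subgroup $G'\subset G\times\C^*$ acts
trivially on $W_w$ and acts on $W$ through an isomorphism with $G$. Hence $G$
fixes $E$. By working equivariantly for $T\times G'$, we see that the
pull-back of $\bZ|_E$ to $H^*_T(W_w)[t]\otimes\bA$ is independent of $t$. So
$\bZ|_E$ is independent of $t$.
\end{proof}

A tube vertex in \eqref{glue} always satisfies the hypothesis of Lemma
\ref{rubber}, since otherwise it could slide.

\subsection{Convexity}
Let $\Gamma$ be a finite graph, with bounded and unbounded edges, mapped to a
Euclidean space affinely on each edge. Let each oriented edge have a vector
$\eps_e$ pointing along its image. We assume that $\eps_e$ changes sign with
the orientation and vanishes exactly when the edge is contracted.

\begin{Lemma}\label{convex}
Suppose the outgoing vectors sum to zero at every vertex except $v$. Then
$$\sum_{e\ni v}|\eps_e|\ \leq\sum_{e\text{ unbounded}}|\eps_e|\ .$$
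If equality holds, every uncontracted edge lies on a half-line starting at
the image of $v$. The total weight along each such half-line is constant and
equals the weight of the edges leaving $v$ in that direction.
\end{Lemma}

\begin{proof}
Let $f$ be the distance from the image of $v$. Consider the derivative of $f$
in the direction $\eps_e$ at the initial vertex of each oriented edge. Since
$f$ is convex, the two derivatives of a bounded edge have sum at most 0, and
the derivative of an unbounded edge is at most $|\eps_e|$. At a vertex with
the same image as $v$, the derivatives sum to $\sum|\eps_e|$. At every other
vertex, they sum to 0. The inequality follows by adding.

In case of equality, $f$ is affine on every edge, so the edges are radial.
Also, no other vertex with the same image as $v$ has an uncontracted edge.
The weights are then constant by balancing.
\end{proof}

\subsection{Fiber classes}\label{fibers}
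Let $B$ be a log variety with an equivariant vector bundle $N$ of rank
$r=3-\dim B\geq1$. Give $\PP(N\oplus\cO)$ the boundary consisting of
$E=\PP(N)$ and the preimage of $\partial B$. An {\em outer insertion} is a
product
$$a=\prod_i\tau_{k_i}(\iota_*\gamma_i)\ ,\qquad\gamma_i\in H^*_T(B)\ ,$$
where $\iota$ is the zero section. The markings of an outer insertion are
integrated out. They are not counted among the $\ell$ markings.

For a partition $\mu$, let $\cF_\mu$ be the $\Aut(\mu)$-invariant part of the
image of
$$H^*_T(E^{\ell(\mu)})\to H^*_T\big((E^\circ)^{\ell(\mu)}\big)\ ,$$
and let $\cF_d=\bigoplus_{|\mu|=d}\cF_\mu$. The classes $\bZ$ with insertion
$a$, for multiples of the class of a line in a fiber, define a vector
$$\bC(a)\in\prod_{d\geq0}\cF_d\otimes\bA\ .$$

\begin{Lemma}\label{span}
If the vectors $\bC(a)$ are matched, then for every $M$ they span
$\bigoplus_{d\leq M}\cF_d\otimes\bR$ over $H^*_T\otimes\bR$.
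\end{Lemma}

\begin{proof}
By \eqref{dim}, the span is a graded submodule after a shift of the grading
of each $\cF_\mu$. By Nakayama's lemma, we may take $T$ trivial. We may then
extend scalars to $\C((u))$ and work in Gromov-Witten theory. Every connected
component of a curve has an end, so over $E^\circ$ the classes agree with
those obtained by forgetting $\partial B$. By \cite[Theorem 2]{PP}, the rule
\eqref{rule} sends an outer insertion to a nonzero multiple of itself plus
outer insertions with smaller $\sum(k_i+1)$. So we may use ordinary
Gromov-Witten descendents.

We use the following genus 0 evaluations with one insertion and one end, see
\cite{MP} for $r=1$ and \cite{HLR} in general. Let $\zeta$ be the hyperplane
class of $E\to B$, let $0\leq j<r$, and let $\theta\in H^*(B)$. Then
\begin{equation}\label{hlr}
\big\langle\tau_k(\iota_*\gamma)\,\big|\,(m,\theta\zeta^j)\big\rangle_0=
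\begin{cases}0&k<rm-1-j\ ,\\[2pt]
\frac{m^j}{(m!)^r}\int_B\gamma\theta&k=rm-1-j\ .\end{cases}
\end{equation}
The map $(m,j)\mapsto rm-1-j$ is a bijection onto the nonnegative integers.
So the matrix \eqref{hlr} is block triangular with invertible diagonal.

Introduce a formal variable for each descendent. The space $\bigoplus\cF_d$
is a free graded commutative algebra, with generators $p_\lambda$ indexed by
a tangency order and a basis element of the image of $H^*(E)$. The generating
series of disconnected invariants is the exponential of the connected series.
Rescale each $p_\lambda$ by $u^2$. A connected curve of genus $g$ with $n$
ends then has weight $u^{2g-2+2n}$. At $u=0$, the generating series becomes
$$\exp\Big(\sum_\lambda f_\lambda\,p_\lambda\Big)\ ,$$
where $f_\lambda$ counts connected genus 0 curves with one end. If the vectors
did not span, the leading term in $u$ of an annihilating functional would
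give a nontrivial polynomial relation among finitely many $f_\lambda$. But
the linear parts of the $f_\lambda$ are independent by \eqref{hlr}, so no
such relation exists.
\end{proof}

\section{Deleting boundary components}\label{removal}

\subsection{Inversion}
Fix $Y$, $I$, and $Y_-$ as in Section \ref{cube}, a class $\beta$, and a
number $\ell$ of markings. We consider degrees of class $\beta$ whose ends
lie on rays of $\Sigma_Y$. On $Y_-$, we allow outer insertions $a_i$ supported
on $D_i$ for $i\in I$. We extend them to the $I$-degeneration along $\cD_i$.

A tropical curve is {\em radial} if it is contained in the union of the rays,
the $\ell$ markings lie at the origin, and the only other vertices are unit
vectors of rays in $I$ carrying fiber classes.

\begin{Lemma}\label{invert}
Suppose that
\begin{enumerate}
\item[(i)] $Y_-$ is matched in class $\beta$ with $\ell$ markings and all
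outer insertions,
\item[(ii)] the fiber classes of the caps over the $D_i$, $i\in I$, are
matched with all outer insertions,
\item[(iii)] in the trivial family of $Y$ and in the $I$-degeneration, every
non-radial tropical curve of the degrees under consideration has a matched
contribution.
\end{enumerate}
Then all degrees of $Y$ of class $\beta$ with ends on rays are matched with
$\ell$ markings.
\end{Lemma}

\begin{proof}
In the trivial family, a radial curve has position $w=0$. By (iii), each
defect $\delta\bZ(Y,s)$ restricts to zero on all boundary divisors of all
models of $W$. By Lemma \ref{deligne}, it suffices to pair the defect with
products $\xi\otimes\bigotimes_{i\in I}\theta_i$ of ordinary cohomology
classes. Here $\xi$ involves the markings and the ends outside $I$, and
$\theta_i$ involves the ends on $D_i$. Only the image of $\theta_i$ in
$\cF_{\beta\cdot D_i}$ matters.

Fix the ends outside $I$. Apply \eqref{num} to $Y_-$ with the pull-back of
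$\xi$ and with outer insertions $a_i$. Only the radial curve can have a
defect. Hence
$$\sum_s c(s)\int\delta\bZ(Y,s)\cdot\xi\otimes\bigotimes_{i\in I}\bC(a_i)=0\ ,$$
where $s$ runs over the choices of tangency orders along the $D_i$ and
$c(s)\neq0$ is the coefficient in \eqref{glue}. By Lemma \ref{span}, we may
replace the $\bC(a_i)$ by arbitrary $\theta_i$.
\end{proof}

We will use three variations, all with the same proof. First, every class may
be multiplied by a fixed class from the evaluation space of $Y_-$. Second,
there may be one more marking, restricted to a $T$-fixed point of $Y^\circ$.
That marking always lies at the origin of $\cP$. Third, the outer insertions
may be limited to any set whose vectors span after inverting the equivariant
parameters.

\subsection{Induction on the curve class}
Fix an ample class $H$ on $Y$. Only finitely many degrees have a given class
$\beta$. By blowing up strata, we can find a model on which the ends of all
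of them lie on rays. Call such a model {\em adapted} to $\beta$.

\begin{Lemma}\label{step}
Let $Y^\dagger$ be adapted to $\beta$, and let $I$ be a set of its boundary
components. Suppose that $Y^\dagger_-$ and all components of the
$I$-degeneration away from the origin are matched, and that $Y$ is matched in
all classes of smaller $H$-degree. Then $Y$ is matched in class $\beta$.

The statement remains true if the number of markings is bounded throughout,
and with the variations above.
\end{Lemma}

\begin{proof}
Let $H^\dagger$ be ample on $Y^\dagger$. Among the unmatched degrees of class
$\beta$, choose one whose lift $\beta^\dagger$ has minimal $H^\dagger$-degree.
Then choose $\ell$ minimal. We check (iii) of Lemma \ref{invert} on
$Y^\dagger$. The components of the trivial family all occur in the
$I$-degeneration.

If a tropical curve has an unmatched vertex, that vertex is the origin. Its
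$H$-degree cannot be smaller than that of $\beta$, so its class on $Y$ is
$\beta$, and its edges lie on rays. By minimality, its class on $Y^\dagger$
is $\beta^\dagger$ and it carries all $\ell$ markings. All other vertices are
therefore contracted in $Y^\dagger$. Balance them by half-lines as in Section
\ref{cube}. Both sides of the inequality of Lemma \ref{convex} equal
$\beta^\dagger\cdot\partial Y^\dagger$. So the curve is radial.
\end{proof}

Taking $I$ to be the whole boundary, we obtain the following result.

\begin{Proposition}\label{all}
Suppose that, for every model of $Y$ obtained by blowing up strata, the
underlying 3-fold with empty boundary is matched, as are the components
$Y_v$, $v\neq0$, of the degeneration along the whole boundary. Then $Y$ is
matched.
\end{Proposition}

\section{Toric log 3-folds}\label{tor}

\subsection{Overview}
We prove Theorem \ref{toric} by induction on the number of markings. The case
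without markings is contained in \cite[Theorem A]{MR4}. A marking at an
interior fixed point can be split off into a copy of $\PP^3$ relative to a
plane, so we start with that geometry. We then treat a marking at an
arbitrary interior point, and finally an unrestricted marking. Throughout
Section \ref{tor}, $T$ is the 3-dimensional torus.

\subsection{Projective space relative to a plane}

\begin{Lemma}\label{plane}
Over $S=\PP^2$ with empty boundary, $\CAP(N)$ is matched with no markings and
arbitrary outer insertions.
\end{Lemma}

\begin{proof}
Write $T=T_S\times G$. Let $\bC_b(a)\in\prod_d\cF_d\otimes\bA$ collect the
classes with insertion $a$ whose curve class projects to $b\in H_2(S,\Z)$.
Let $\bC'_b(a')$ be the same vector for the opposite cap. For $b=0$,
localization on $S$ factors both into 1-leg capped descendent vertices, which
are matched by \cite[Theorem 8]{PP}. We use induction on $b$, for all $N$ at
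once.

Let $b>0$, fix $d$, and let $d_0=d+N\cdot b$. The toric 3-fold $\bQ(N)$ is
matched by \cite{PP} and degenerates to the union of the two caps. Taking
defects, we find
$$\big\langle\delta\bC_b(a),\bC'_0(a')\big\rangle_d+
\big\langle\bC_0(a),\delta\bC'_b(a')\big\rangle_{d_0}=0\ ,$$
where $\langle\,,\rangle_d$ is the nondegenerate gluing pairing on $\cF_d$,
and $\cF_{d_0}=0$ if $d_0<0$. Allow $a$ to be a linear combination over
$H_T^*\otimes\bR$. By Lemma \ref{span}, $\delta\bC_b(a)_d$ vanishes whenever
$\bC_0(a)_{d_0}$ does. By Lemma \ref{span} again,
$$\delta\bC_b(a)_d=\Theta\,\bC_0(a)_{d_0}$$
for a linear map $\Theta:\cF_{d_0}\otimes\bR\to\cF_d\otimes(\bA/\bR)$. In
bases of $T_S$-equivariant classes, the entries of $\Theta$ are polynomials in
$t$.

For $\gamma\in H^*_{T_S}(S)$, let $\bM_b(\gamma)$ be the operator given by the
tube with the single primary insertion $\tau_0(\gamma[S_\infty])$. It is
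matched by \cite[Theorem A]{MR4} and independent of $t$ by Lemma
\ref{rubber}. Let $\omega$ be an equivariant ample class on $S$, and expand
$$\eta=\frac{\omega}{t+c_1(N)}$$
in powers of $1/t$. We have $\omega=\eta\,[S_0]-\eta\,[S_\infty]$.

The insertion $\tau_0(\omega)$ multiplies $\bC_b(a)$ by $\omega\cdot b$. On
the Gromov-Witten side, this follows from the divisor equation and the
formula of \cite[Section 2.4]{PP} for parts equal to 1, which cancels the
correction terms. After degenerating to the normal cone of $S_\infty$, we
obtain
$$(\omega\cdot b)\,\bC_b(a)=\bC_b\big(\tau_0(\eta[S_0])\,a\big)-
\sum_{b_1+b_2=b}\bM_{b_2}(\eta)\,\bC_{b_1}(a)\ .$$
For $b=0$, the equation reads
$\bC_0(\tau_0(\eta[S_0])a)=\bM_0(\eta)\bC_0(a)$. Taking defects for our $b$
therefore yields
$$(\omega\cdot b)\,\Theta=\Theta\,\bM_0(\eta)-\bM_0(\eta)\,\Theta\ .$$
Since $\bM_0(\eta)=O(1/t)$, the highest power of $t$ in $\Theta$ cannot occur
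on the right. Hence $\Theta=0$.
\end{proof}

\begin{Lemma}\label{P3}
The space $\PP^3$ relative to a toric plane is matched with arbitrary
descendents at the opposite fixed point.
\end{Lemma}

\begin{proof}
We use induction on the degree $d$. Degenerate $\PP^3$, with empty boundary,
to the normal cone of a fixed point. One component is the geometry in
question, and the other is a cap over $\PP^2$. Place the given descendents at
the point and an outer insertion $a$ on the opposite plane. In total degree
$d$, the first component receives degree at most $d$. Equality holds exactly
when the cap receives a fiber class. By \cite{PP} and Lemma \ref{plane}, the
defect in degree $d$ pairs to zero with every $\bC_0(a)$. It vanishes by Lemma
\ref{span}.
\end{proof}

\subsection{Markings in the interior}
Let $\ell\geq1$. For the rest of Section \ref{tor}, we assume that all toric
log 3-folds are matched with at most $\ell-1$ markings.

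\begin{Lemma}\label{fixed}
Every toric log 3-fold is matched with at most $\ell-1$ markings together
with any number of further markings restricted to interior fixed points.
\end{Lemma}

\begin{proof}
By localization, we may multiply by the class of a fixed point at each
unrestricted marking. If the point is interior, the marking becomes one of
the restricted ones. So assume these points lie on the boundary.

Degenerate to the normal cones of all interior fixed points, and let the
restricted markings follow the strict transforms of the constant sections.
Pull back all other insertions from $Y$. The class of a boundary point
vanishes on the new copies of $\PP^3$. These components therefore carry only
descendents at the fixed point opposite their boundary, and Lemma \ref{P3}
applies. All other vertices are toric and have at most $\ell-1$ markings.
\end{proof}

\begin{Proposition}\label{point}
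Let $Y$ be toric, and let $o\in Y^\circ$ have stabilizer $T_o$. With at most
$\ell$ markings, the restriction of $\bZ(Y,s)$ to $\{\ev_1=o\}$ is
$T_o$-equivariantly matched.
\end{Proposition}

\begin{proof}
We use induction on the minimal dimension $k$ of an orbit in
$\overline{T\cdot o}\cap Y^\circ$. This locus is connected and fixed by
$T_o$, so the restricted class does not change as $o$ moves within it. We may
therefore assume that $T\cdot o$ has dimension $k$ and is closed in
$Y^\circ$. The case $k=0$ is Lemma \ref{fixed}.

Let $k\geq1$, and let $\tau$ be the cone of the orbit in the fan of $Y$.
Choose a maximal cone $\tau\times\sigma$. Since the orbit is closed in
$Y^\circ$, the $k$-dimensional cone $\sigma$ lies in $\Sigma_Y$. We use a
second induction on $H\cdot\beta$. Choose a rational ray $\rho$ through the
relative interior of $\sigma$. If $k\geq2$, choose $\rho$ to contain no end of
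any degree of class $\beta$. Let $Y^\dagger$ be a model adapted to $\beta$
which has $\rho$ as a ray. Let $D$ be the divisor of $\rho$, and let
$I=\{D\}$.

We apply Lemma \ref{step} for the torus $T_o$, with the first marking at $o$
and at most $\ell-1$ others. The interior of $Y^\dagger_-$ contains the orbit
of $\tau\times\rho$, which has dimension $k-1$.

If $k\geq2$, there are no ends on $D$, so no outer insertions are needed. Then
$Y^\dagger_-$ is matched by induction on $k$. The vertices away from the
origin are toric with at most $\ell-1$ markings.

If $k=1$, then $T_o$ acts on $D$ as its 2-dimensional torus. After
localization, $H^*_{T_o}(D)$ is spanned by the classes of fixed points. An
outer insertion involving a fixed point of $\partial D$ gives the zero vector
in every $\cF_d$. So outer insertions at the fixed points of $D^\circ$
suffice. These are interior fixed points of $Y^\dagger_-$ and of the cap over
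$D$. In $Y^\dagger_-$, the point $o$ can also be moved to an interior fixed
point. All hypotheses of Lemma \ref{step} now follow from Lemma \ref{fixed}.
\end{proof}

\subsection{Proof of Theorem \ref{toric}}
Let $W^\dagger$ be a model of the evaluation space with $\ell$ markings on
which $\bZ$ is defined. It is a nonsingular projective toric variety on which
$T$ acts diagonally. We must show that $\delta\bZ$ vanishes on each component
$V$ of the $T$-fixed locus.

The component $V$ is the toric stratum of a cone
$\sigma_\partial\times\sigma_\circ$, where $\sigma_\partial$ is spanned by
boundary rays and $\sigma_\circ$ by the other rays. The linear span of this
cone contains the diagonal image of the cocharacters of $T$. So $\ev_1$ maps
the cone onto a 3-dimensional subcone of a maximal cone
$\tau_\partial\times\tau_\circ$ of $Y$. It follows that $\sigma_\partial$ maps
onto a subcone of $\tau_\partial$ of full dimension, and that the copy of
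$\tau_\circ$ in the first factor is a face of $\sigma_\circ$. Let
$V'\supset V$ be the stratum of $\sigma_\partial\times\tau_\circ$.

Let $w$ be an integral point in the relative interior of $\sigma_\partial$,
and let $v\in\tau_\partial$ be the position of the first marking. In the
component $Y_v$ of the trivial family, choose a point $o$ on the orbit of
$\tau_\circ$. The point is interior, and $T_o$ is the subtorus spanned by
$\tau_\circ$. Generically, $W_w$ maps to the stratum of $\sigma_\partial$ as
the quotient by the subtorus spanned by $\sigma_\partial$. That subtorus acts
transitively on the orbit of $o$. Hence
$$\{\ev_1=o\}\subset W_w$$
surjects onto $V'$.

Let $\C^*$ scale the base of the trivial family. An element
$(g,z)\in T\times\C^*$ acts on $Y_v$ as $g\cdot v(z)^{-1}$. So the subgroup
$$G_v=\{\,(g\cdot v(z),z)\ |\ g\in T_o,\ z\in\C^*\,\}$$
acts on $Y_v$ through $T_o$. Restrict \eqref{glue} to $\{\ev_1=o\}$,
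equivariantly for $G_v$. The vertex $v$ is matched by Proposition
\ref{point}. All other vertices are toric with at most $\ell-1$ markings.
Therefore
$$\delta\bZ|_V\in H^*(V)\otimes H^*_T\otimes(\bA/\bR)$$
vanishes on the Lie algebra of $T_o\cdot v(\C^*)$. As $w$ varies, these Lie
algebras have Zariski dense union in the Lie algebra of $T$. Hence
$\delta\bZ|_V=0$. \qed

\section{Caps and tubes}\label{bundles}

\subsection{Overview}
To apply Proposition \ref{all} to a general log 3-fold, we need caps and tubes
over log surfaces. These will always be considered equivariantly for $G$, and
also for any torus $T$ which is specified on the surface. The argument depends
on whether the curves meet the boundary of the base. The two cases are
treated in Sections \ref{miss} and \ref{meet}, and are applied in Sections
\ref{curves} and \ref{surfaces}.

\subsection{Classes which miss the boundary of the base}\label{miss}
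A {\em toric bundle} $Y\to B$ over a log variety has as fiber a toric log
variety $\Phi$ and is associated to a principal bundle for the torus of
$\Phi$. The boundary consists of the fiberwise boundary and the preimage of
$\partial B$, so $\Sigma_Y=\Sigma_B\times\Sigma_\Phi$. Let $I$ be the set of
components of the preimage of $\partial B$.

\begin{Lemma}\label{nomeet}
Let $b\in H_2(B,\Z)$ have intersection 0 with every component of
$\partial B$. Suppose $Y_-$ is matched, as are the components of the
$I$-degeneration over nonzero points of $\Sigma_B$. Suppose $Y$ is matched in
all base classes of smaller degree for an ample class on $B$. Then $Y$ is
matched in base class $b$.
\end{Lemma}

\begin{proof}
Write positions as $w=(w_B,w_\Phi)$. Let $\bZ^0(s,w)$ be the part of
\eqref{glue} given by tropical curves which lie entirely over
$0\in\Sigma_B$. It is the same for the trivial family and the
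$I$-degeneration, and it vanishes unless $w_B=0$. We prove that $\bZ(Y,s)$ and
all $\bZ^0(s,w)$ are matched, by induction on the degree of $s$ for an ample
class on $Y$.

In either family, suppose a tropical curve has an unmatched vertex. That
vertex lies over 0 and has base class $b$, so all other vertices are
contracted in $B$. The numbers $\beta_v\cdot\cD_i$ are nonnegative and sum to
0, so they vanish. By \eqref{bal} and Lemma \ref{convex}, the projection to
$\Sigma_B$ contracts every edge. The curve is therefore the disjoint union of
a part over 0 and a part $\gamma'$ with matched vertices. For fixed nonempty
$\gamma'$, the sum over the first part is a class $\bZ^0$ of smaller degree.
Hence the defect of \eqref{glue} is $\delta\bZ^0(s,w)$ in both families.

In particular, $\delta\bZ(Y,s)$ restricts to zero on $E_w$ if $w_B\neq0$. By
Lemma \ref{deligne}, it suffices to pair the defect with logarithmic classes
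$\xi$ on the evaluation space of $Y_-$. Such a class requires only a conical
subdivision in the coordinates $w_\Phi$. So $\xi$ pulls back to a model of
$\cW$ all of whose vertices have $w_\Phi=0$. The defect of \eqref{num} for
$Y_-$ then comes from $w=0$ alone, and we find
$\int\delta\bZ(Y,s)\cdot\xi=0$. Thus $\bZ(Y,s)$ is matched. By \eqref{glue}
for the trivial family, so are the $\bZ^0(s,w)$.
\end{proof}

\subsection{Classes which meet the boundary of the base}\label{meet}
Let $S$ be a log surface with an action of $T$. We fix a class $H$ on $S$ and
a subset $L\subset\Sigma_S$ in one of two ways.
\begin{enumerate}
\item[(A)] $H$ is ample and $L=\{0\}$.
\item[(B)] $T$ is trivial and $S$ is a tube over a log curve $C$ with
$\partial C\neq\emptyset$. The class $H$ is the pull-back of a point of $C$,
and $L=\{0\}\times\R\subset\Sigma_C\times\R$.
\end{enumerate}
In case (B), the Euclidean norm is taken in the product coordinates. In both
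cases, the component $S_x$ of the trivial family of $S$ is isomorphic to $S$
for $x\in L$. For $x\notin L$, it is a tube over a boundary curve or a toric
surface.

Consider a degree on a cap or a tube over $S$ with ends $\eps_j=(x_j,h_j)$.
Its {\em shadow} $\sigma$ consists of the base class $b$ and the nonzero
vectors $x_j$, with vectors on a common half-line added together. Let
$|\sigma|=\sum_j|x_j|$. We order shadows lexicographically by
$(H\cdot b,|\sigma|)$. There are no infinite descending chains of shadows with
effective base classes.

\begin{Proposition}\label{main}
Let $\sigma$ be a shadow with $H\cdot b>0$ and $|\sigma|>0$. Suppose that, for
all equivariant line bundles,
\begin{enumerate}
\item[(i)] $\bQ(N)$ over $S$ is matched,
\item[(ii)] caps and tubes over $S_x$ are matched for $x\notin L$,
\item[(iii)] caps and tubes over $S$ are matched in all smaller shadows.
\end{enumerate}
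Then all caps and tubes over $S$ are matched in shadow $\sigma$.
\end{Proposition}

\begin{proof}
After some preparation, we treat negative caps, then tubes, and then
arbitrary caps.

\vspace{8pt}
\noindent{\bf Step 0. The principal vertex.}
All our degenerations will lie over subdivisions of the trivial family of
$S$. Each component is a cap or a tube over some $S_x$.

Let $\gamma$ be a tropical curve of total shadow $\sigma$. By (ii) and (iii),
a vertex $v$ can be unmatched only if it lies over $L$ and has $H$-degree
$H\cdot b$. Then all other vertices have $H$-degree 0, and the projection of
$\gamma$ to $\Sigma_S$ is balanced away from $v$. By Lemma \ref{convex},
either $v$ has smaller shadow, or $v$ has shadow $\sigma$ and the projection
is a union of half-lines from the image of $v$. In the second case, we call
$v$ {\em principal}. Only a principal vertex can be unmatched. If it lies over
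$0$, all other vertices are contracted in every model of $S$.

We define a class $\Pi$ on the evaluation spaces for shadow $\sigma$. In case
(A), let $\Pi=1$. In case (B), choose a direction $\rho$ of $\sigma$ not
contained in $L$. It determines a boundary curve $F_\rho\cong\PP^1$ of a model
of $S$, on which the torus of the tube $S\to C$ acts nontrivially. Let
$$\Pi=\sum_{j\,:\,x_j\in\rho}n_j\ \ev_j^*[\mathrm{pt}]\ ,$$
where $n_j$ is the lattice length of $x_j$, and the point class is pulled
back from $F_\rho$. The class has two properties.

If the principal vertex lies over $L\setminus\{0\}$, then $W_w$ maps to a
boundary point of $F_\rho$ at each of these ends. So $\Pi$ annihilates the
contribution of $\gamma$.

If the principal vertex lies over $0$, multiplying the contribution by $\Pi$
is the same as multiplying the class of the principal vertex by its own
$\Pi$. Indeed, at a vertex over a nonzero point $x\in\rho$, the curves project
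to fibers of $S_x\to F_\rho$. The incoming and outgoing ends therefore define
the same 0-cycle on $F_\rho$, and $\Pi$ is pulled back from the space of such
cycles.

Next, we compare the principal vertex with the total degree. For a degree $s$
on $\CAP(N)$, define the {\em weight} and the {\em length} by
$$d(s)=\beta\cdot S_0=\sum_jh_j+N\cdot b\ ,\qquad
\nu(s)=\sum_j|\eps_j|+d(s)\ .$$
For a degree on $\TUBE(N)$, let $\nu(s)=\sum_j|\eps_j|$. Consider the trivial
family of a cap or a tube, or the $I$-degeneration of $\bQ(N)$ for
$I=\{S_\infty\}$. Let $v$ be principal over $0$. Every other vertex is
contracted in $S$, so it is balanced after we attach vertical half-lines of
nonnegative weights. The weights are its intersection numbers with those
sections which are not in the boundary. Lemma \ref{convex} yields
\begin{equation}\label{nu}
\nu(s_v)\leq\nu(s)\ .
\end{equation}
In case of equality, $\gamma$ is a {\em star}: a union of half-lines from $v$,
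of which the vertical ones may terminate at caps with fiber classes. We order
the pairs $(\nu,\ell)$ lexicographically.

Finally, suppose a degree on a cap has an end with $x_j\neq0$ and $h_j>0$. We
call such an end {\em oblique}. The interior of $D(\eps_j)$ is a
$\C^*$-bundle over a curve, and $G$ acts nontrivially on its fibers. So all
$G$-fixed points of every model of $W$ lie on the boundary.

\vspace{8pt}
\noindent{\bf Step 1. Negative weight.}
We claim that $\Pi\cdot\bZ$ is matched for every degree of shadow $\sigma$ and
negative weight on any $\CAP(N)$.

For fixed $N$, there are finitely many such degrees. We use induction on
$(\nu,\ell)$. Vertices contracted in $S$ meet $S_0$ nonnegatively. So a
principal vertex over $0$ meets $S_0$ negatively, and must be the origin. By
\eqref{nu}, after multiplication by $\Pi$, the only possibly unmatched
contribution is that of a star at the origin with all markings at its center.
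This holds in the trivial family and, when the ends lie on rays, in the
$I$-degeneration.

In particular, $\Pi\cdot\delta\bZ$ restricts to zero on all boundary divisors.
If there is an oblique end, the class vanishes on the $G$-fixed locus and is
therefore zero. Otherwise, all ends lie on rays after we pass to a model of
$S$. Then Lemma \ref{invert} applies with $I=\{S_\infty\}$ and $Y_-=\bQ(N)$.

\vspace{8pt}
\noindent{\bf Step 2. Tubes.}
Suppose a degree $s$ of shadow $\sigma$ on $\TUBE(N)$ is unmatched, with
$(\nu_0,\ell_0)$ minimal. By Lemma \ref{rubber}, it is enough to show that its
$T$-equivariant defect vanishes. It is even enough to show that
$\Pi\cdot\delta\bZ$ vanishes. For in case (B), the 3-fold is also a tube in
the direction of $L$, up to a change of model. For the resulting map $\kappa$
of Lemma \ref{rubber}, $\kappa_*\Pi$ is a positive number.

For $k>0$, let
$$N'=N(-k\,\partial S)\ .$$
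The tubes of $N$ and $N'$ have a common model. Their height functions are
related by $h'=h+k\varphi(x)$, where $\varphi$ is the sum of the boundary
coordinates of $S$. We continue to measure lengths with $h$. Since $\varphi$
is balanced at vertices contracted in $S$, \eqref{nu} remains valid for
$\CAP(N')$. The weight of a degree on $\CAP(N')$ is still
$\sum h_j+N\cdot b$, so
$$\nu=\sum_j\big(|\eps_j|+h_j\big)+N\cdot b\ .$$
Only finitely many degrees on $\CAP(N')$ have shadow $\sigma$ and
$\nu\leq\nu_0$. For each of them, the total order $m$ of the vertical ends
satisfies $2m\leq\nu_0-N\cdot b$. If there is no end which is oblique for
$N'$, the weight is
$$m+N\cdot b-k\,(\partial S\cdot b)\ .$$
Since $\partial S\cdot b>0$, we can choose $k$ so large that this number is
always negative. We also require that all non-vertical ends of $s$ have
$h'>0$.

We claim that $\Pi\cdot\bZ$ is matched on $\CAP(N')$ in shadow $\sigma$
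whenever $(\nu,\ell)<(\nu_0,\ell_0)$, with any outer insertion on $S_0$. For
negative weight, use Step 1. Otherwise there is an oblique end, and we use
induction on $(\nu,\ell)$. In the trivial family, the outer insertion lies at
the origin. Consider a position $w\neq0$. A principal tube vertex over $0$ is
matched by \eqref{nu} and the minimality of $s$. A principal vertex at the
origin has strictly smaller $(\nu,\ell)$. So $\Pi\cdot\delta\bZ$ vanishes on
all boundary divisors, hence on the $G$-fixed locus. The claim follows.

Delete the downward vertical ends from $s$. The result is a degree
$\widetilde s$ on $\CAP(N')$ of length $\nu_0$ with an oblique end. Let $\mu$
be the partition formed by the deleted ends. Let
$\theta\in H^*_T(S^{\ell(\mu)})$ be invariant under $\Aut(\mu)$. By Lemma
\ref{span}, there is a linear combination $a$ of outer insertions, with
coefficients polynomial in $t$, for which $\bC(a)=\theta$ in $\cF_{|\mu|}$.
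Let
$$\delta=\Pi\cdot\delta\bZ\big(\CAP(N'),\widetilde s\,\big)\ ,$$
taken with $\ell_0$ markings and the insertion $a$.

Let $w$ be the position at which all markings and ends issue from $(0,1)$.
Choose a model $W^\dagger$ which carries $\delta$ and contains $E=E_w$. By the
claim and \eqref{nu}, the only tropical curves away from position 0 which can
contribute to $\delta$ are stars centered at $(0,h)$, $h>0$, with all markings
at the center. So $\delta$ restricts to zero on every boundary divisor except
$E$.

As in Lemma \ref{rubber}, let $G'\subset G\times\C^*$ be the subgroup which
acts trivially on $W_w$. It shows that $G$ fixes $E$. Thus $E$ is the source
or the sink of the $G$-action on $W^\dagger$. Every other fixed component lies
in another boundary divisor, where $\delta$ vanishes. The equivariant
cohomology of $W^\dagger\setminus E$ injects into that of its fixed locus,
since the Bia\l ynicki-Birula stratification is equivariantly perfect
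\cite{Kirwan}. So $\delta$ is a push-forward from $E$, and
\begin{equation}\label{divis}
\delta|_E\ \text{ is divisible by }\ \lambda t+c_1^T(N_E)\ ,\qquad
\lambda\neq0\ .
\end{equation}

Now compute $\delta|_E$ by \eqref{glue} at $w$, equivariantly for
$T\times G'$. At vertices over $x\neq0$, the group $G'$ also translates $S_x$.
Matched classes remain matched for this action by Lemma \ref{rubber} or
Theorem \ref{toric}. So only the star contributes. Its center is a tube on
which $G'$ acts trivially, and it is glued to the vector $\bC(a)$ at the
origin.

The tube degrees which occur have $(\nu,\ell)=(\nu_0,\ell_0)$. By \eqref{nu}
and minimality, their classes $\Pi\cdot\delta\bZ$ vanish on every boundary
divisor at which a vertical end has nonzero position. By Lemma
\ref{deligne}, we may replace $\bC(a)$ by $\theta$. The pull-back of
$\delta|_E$ to $W_w$ is therefore a nonzero multiple of the $T$-equivariant
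class
\begin{equation}\label{tubeclass}
\mathrm{pr}_*\Big(\theta\cdot\Pi\cdot\delta\bZ\big(\TUBE(N),s\big)\Big)\ ,
\qquad\mathrm{pr}:W_w\times S^{\ell(\mu)}\to W_w\ .
\end{equation}
So $\delta|_E$ is independent of $t$. By \eqref{divis}, it vanishes. Hence
\eqref{tubeclass} is zero for every $\theta$. By Lemma \ref{deligne} again,
products of classes from $\LH^*_T(W_w)$ with such $\theta$ suffice to test
$\Pi\cdot\delta\bZ(\TUBE(N),s)$. This class vanishes, a contradiction.

\vspace{8pt}
\noindent{\bf Step 3. Arbitrary caps.}
Fix a degree of shadow $\sigma$ on $\CAP(N)$, and fix $\alpha$. Choose a
component $F$ of $\partial S$ with $F\cdot b>0$. In case (B), take $F$ to be a
fiber. Blow up $S\times\mathbb A^1$ along $F\times0$, and twist $N$ by $k$
times the exceptional divisor. The cap of this line bundle is a degeneration
of $\CAP(N)$ which is trivial away from 0.

By Steps 0 and 2, the only possibly unmatched vertices are principal caps.
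Their line bundles have the form $N_0(kF)$, where $N_0$ belongs to a finite
set independent of $k$. Suppose such a vertex has $n$ ends, of which $n'$ are
vertical, and has $\ell$ markings. Then $n-n'\leq|\sigma|$ and
$$c_{s_v}=\sum_jh_j+\big(N_0+kF+c_1(T_S^{\log})\big)\cdot b\ \geq\
n'+k-\mathrm{const}\ .$$
For large $k$, the dimension \eqref{dim} exceeds the dimension $2n+3\ell$ of
the evaluation space. The class of the vertex then has negative cohomological
degree and vanishes in both theories. By \eqref{num}, the given class is
matched.
\end{proof}

\subsection{Bundles over curves}\label{curves}

\begin{Proposition}\label{curve}
Let $C$ be a log curve with a line bundle $M$. The following toric bundles
over $C$ are matched:
\begin{enumerate}
\item[(a)] bundles whose fiber has empty boundary, for the 2-dimensional
torus,
\item[(b)] caps and tubes over the surface $\bQ(M)$, for the 2-dimensional
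torus,
\item[(c)] caps and tubes over the surfaces $\TUBE(M)$ and $\CAP(M)$, for
$G$.
\end{enumerate}
\end{Proposition}

We first record how hypothesis (i) of Proposition \ref{main} will be checked.

\begin{Lemma}\label{Q}
Let $S$ be a log surface for whose boundary curves (b) holds. Suppose
$\PP(N\oplus\cO)$ with empty boundary is $G$-equivariantly matched over every
iterated blow-up of $S$. Then $\bQ(N)$ over $S$ is $G$-equivariantly matched.
\end{Lemma}

\begin{proof}
Blowing up strata of $\bQ(N)$ amounts to blowing up nodes of $\partial S$. In
Proposition \ref{all}, a component over a boundary curve $F$ is a cap or a
tube over $\bQ(N|_F)$. If $F$ is exceptional, the component is toric. The
components over the nodes are also toric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{curve}]
First let $C$ have genus 0. If there are at most two boundary points, the
bundles are toric and Theorem \ref{toric} applies. So assume there are at
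least three.

In (a), the boundary components are disjoint. The underlying 3-fold and all
components in Proposition \ref{all} are toric, which proves (a). In (b) and
(c), the degrees of base class 0 on $C$ are matched by Lemma \ref{nomeet},
since $Y_-$ and the other components there are toric. All remaining degrees
have shadows with $H\cdot b>0$ and $|\sigma|>0$. We apply Proposition
\ref{main} inductively to three surfaces in turn.

For $S=\bQ(M)$, use case (A) with $T$ the torus of $S\to C$. Hypothesis (i) is
(a), and the surfaces $S_x$ are toric. This proves (b).

For $S=\TUBE(M)$, use case (B). The surfaces $S_x$ with $x\notin L$ are toric.
Hypothesis (i) follows from Lemma \ref{Q}, because every rational surface
with a line bundle is deformation equivalent to a toric one.

For $S=\CAP(M)$, use case (A). Hypothesis (i) follows in the same way. The
surfaces $S_x$ are toric or are tubes over $C$. This proves (c).

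For higher genus, we degenerate $C$ and control the vanishing cohomology by
monodromy, as in \cite{ABPZ,MR3}. Degeneration to the normal cone of a point
adds only toric components, so we may assume $\partial C$ contains a point
$c$. The toric bundle is defined by two line bundles, which we deform to
powers of $\cO(c)$. Choose a family of pointed nodal curves over a
nonsingular projective curve which contains $C$ and a fiber with nonsingular
rational components. The toric bundle extends over the family, and the degree
$s$ is monodromy invariant. Hence $\delta\bZ$ is a monodromy invariant class
on a model of $W$.

The monodromy representation is semisimple \cite[Th\'eor\`eme 4.2.6]{D2}, so
it suffices to pair $\delta\bZ$ with invariant classes. These extend to a
nonsingular model of $\cW$ \cite[Th\'eor\`eme 4.1.1]{D2}. Both statements hold
equivariantly by approximation of the Borel construction. Apply \eqref{num}
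at the chosen fiber. All vertices are bundles with the same fiber over log
curves of genus 0, or components of their trivial families. We have treated
these bundles. The components of the trivial families are toric or are again
of the types (a)--(c), and Lemma \ref{rubber} supplies the equivariance in
their tube directions. Hence $\delta\bZ=0$.
\end{proof}

\subsection{Bundles over surfaces}\label{surfaces}

\begin{Proposition}\label{surface}
Let $S$ be a log surface whose underlying surface is admissible. Then all
caps and tubes over $S$ are $G$-equivariantly matched.
\end{Proposition}

\begin{proof}
We use induction on the shadow in case (A), with $T$ trivial. By Proposition
\ref{curve}(c) and Theorem \ref{toric}, all the required components over
nonzero points of $\Sigma_S$ are matched. If $|\sigma|=0$, apply Lemma
\ref{nomeet}, where $Y_-$ is matched by admissibility. If $|\sigma|>0$, apply
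Proposition \ref{main}, where (i) holds by Lemma \ref{Q}.
\end{proof}

\begin{Proposition}\label{adm}
Birationally ruled surfaces are admissible.
\end{Proposition}

\begin{proof}
Let $S$ be birationally ruled, with empty boundary and a line bundle $N$.
Since blow-ups of $S$ are again birationally ruled, we need only treat the
three bundles over $S$. The case $S=\PP^2$ is toric. Otherwise, $S$ is
deformation equivalent to the blow-up of a split $\PP^1$-bundle over a curve
$C$ at points in distinct fibers. The line bundle deforms with $S$, because
$H^2(S,\cO_S)=0$.

Degenerate $C$ to the normal cones of the images of these points, and let the
centers of the blow-up follow the strict transforms of the constant sections.
The family is trivial away from 0, and $N$ extends. The main component is a
surface $\bQ(M)$ over a log curve. The other components are toric. We conclude
by Proposition \ref{curve}(a,b) and Theorem \ref{toric}. The components of
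their trivial families are matched by the same two results.
\end{proof}

\section{General log 3-folds}\label{final}

\subsection{Blow-ups}
In Section \ref{final}, the torus is trivial. Let $X$ be a nonsingular
projective 3-fold with empty boundary. Let $V\subset X$ be a connected
nonsingular subvariety of codimension $r\geq1$ with normal bundle $N$. Let $Y$
be the blow-up of $X$ along $V$, with the exceptional divisor $E$ as boundary.
Let $Y_V$ be $\PP(N\oplus\cO)$ with boundary $E$. If $r=1$, then $Y$ is $X$
with boundary $V$.

\begin{Lemma}\label{blow}
Suppose $Y_V$ and the tubes over $E$ are matched. Then $X$ is matched if and
only if $Y$ is matched.
\end{Lemma}

\begin{proof}
The degeneration of $X$ to the normal cone of $V$ has components $Y$, $Y_V$,
and tubes over $E$. So $X$ is matched if $Y$ is.

Conversely, suppose $X$ is matched and $Y$ is not. Let $H$ be ample on $X$.
Among the unmatched degrees of $Y$, minimize first the $H$-degree of the image
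class $\beta\in H_2(X,\Z)$ and then $\ell$. A degree $s$ over $\beta$ is
determined by its tangency orders. For effective classes, their sum is bounded
by some $M$, since $H-\varepsilon E$ is ample for small $\varepsilon>0$.

In the trivial family of $Y$, a nonzero position moves a marking away from the
origin. So all defects over $\beta$ with $\ell$ markings vanish on the
boundary. By Lemma \ref{deligne}, they may be tested against
$\xi\otimes\theta$ with $\xi\in H^*(X^\ell)$ and $\theta\in\cF_\mu$.

Apply \eqref{num} to $X$ with $\xi$ and an outer insertion $a$ along $V$. In a
term with a defect, the component $Y$ carries all $\ell$ markings and $Y_V$
carries a fiber class. Hence
$$\sum_{s\text{ over }\beta}c(s)\int\delta\bZ(Y,s)\cdot\xi\otimes\bC(a)=0\ .$$
By Lemma \ref{span}, applied to all $d\leq M$ at once, every defect in the sum
vanishes. This is a contradiction.
\end{proof}

\begin{Proposition}\label{birat}
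For nonsingular projective 3-folds with empty boundary, being matched is a
birational invariant.
\end{Proposition}

\begin{proof}
By weak factorization \cite{AKMW}, it suffices to compare $X$ with its blow-up
$\widetilde X$ along a point or a nonsingular curve $V$. The surface $E$ is
birationally ruled, so its caps and tubes are matched by Proposition
\ref{adm}.

If $V$ is a point, $Y_V$ is toric. If $V$ is a curve, $N$ deforms to a sum of
line bundles. Then $\PP(N\oplus\cO)$ with empty boundary is matched by
Proposition \ref{curve}(a), and $Y_V$ is matched by Lemma \ref{blow} for the
divisor $E\subset\PP(N\oplus\cO)$.

Now apply Lemma \ref{blow} to $V\subset X$ and to $E\subset\widetilde X$. Both
$X$ and $\widetilde X$ are matched exactly when $Y$ is.
\end{proof}

\subsection{Proof of Theorem \ref{reduction}}
We check the hypotheses of Proposition \ref{all}. Let $Y^\dagger$ be obtained
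from $Y$ by blowing up strata. Its underlying 3-fold is matched by Proposition
\ref{birat}. Each boundary component of $Y^\dagger$ is an iterated blow-up of
a component of $\partial Y$ or is birationally ruled, and is therefore
admissible.

In the degeneration along the whole boundary, the components over surfaces are
matched by Proposition \ref{surface}. The components over curves are matched
by Proposition \ref{curve}(c). The components over points are toric. \qed

\subsection{Proofs of Theorem \ref{ruled} and Corollary \ref{cor}}
Since $\PP^3$ is matched by \cite{PP}, the first statement of Theorem
\ref{ruled} is a case of the second. The underlying 3-fold is matched by
Proposition \ref{birat}, and the boundary components are admissible by
Proposition \ref{adm}. Theorem \ref{reduction} applies.

Part (i) of Corollary \ref{cor} follows, since nonsingular surfaces of degree
at most 3 are rational. In part (ii), $H^1(Y,K_Y)=0$, so the boundary is
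connected. By adjunction, every component has a nonzero effective
anti-canonical divisor, and is therefore birationally ruled. \qed

\end{document}
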